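# The exponent 1/4 for all nonlinear Roth and corner averages over finite fields, and a counterexample to the Bourgain–Chang conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Chang proved a smoothing estimate with decay $p^{-1/10}$ for the bilinear average along the parabola $(t,t^2)$. Lewko recently raised the exponent to $1/4$. For general polynomial curves, and for the stronger two-dimensional "corner" form of the inequality, the best known exponent was $1/8$. We prove the corner inequality with exponent $1/4$ for every nonlinear rational curve, and show that this exponent is optimal in every large field. The main tool is a gap principle: the operator norm of a matrix of exponential sums grows like an integer power of $\sqrt q$. We also disprove the conjectured decay $p^{-1/2+\varepsilon}$ for the original operator over prime fields.

## 1. Introduction

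Let $k=\mathbb F_q$ have characteristic $p$. Averages $\mathbb E$ and norms $\|\cdot\|_r$ use the uniform probability measure. For a matrix, $\|\cdot\|$ is the $\ell^2\to\ell^2$ operator norm. The degree of a rational function is the larger of the degrees of its numerator and denominator in lowest terms.

Call $P,Q\in k(t)$ a **$d$-admissible pair** if both have degree at most $d$ and $1,P,Q$ are linearly independent over $k$, or equivalently over $\bar k$. Let $U\subset\mathbb A^1$ be the complement of their poles. For complex functions $f_1,f_2$ on $k$ and $f,g$ on $k^2$, put

$$
\mathcal A(f_1,f_2)(x)=\frac1q\sum_{t\in U(k)}f_1(x+P(t))\,f_2(x+Q(t)),
$$

$$
\mathcal C(f,g)(x,y)=\frac1q\sum_{t\in U(k)}f(x+P(t),y)\,g(x,y+Q(t)).
$$

### Previous results

The basic problem is to find the largest $\gamma$ for which

$$
\|\mathcal A(f_1,f_2)-\mathbb Ef_1\,\mathbb Ef_2\|_2\ll q^{-\gamma}\|f_1\|_2\|f_2\|_2. \tag{1}
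$$

**The parabola.** For $(P,Q)=(t,t^2)$ and $q=p$, Bourgain and Chang [BC] obtained $\gamma=1/10$. Dong, Li and Sawin [DLS] improved this to $1/8$, and Kavrut and Wu [KW] to $3/16$. Lewko [Le] obtained $1/4$ for all odd $q$, by evaluating Gauss sums and recognising a multiplicative convolution. Bourgain and Chang left open whether every $\gamma<1/2$ works in prime fields. This is stated as their conjecture in [KW, Conjecture 1.1].

**Other curves.** Bourgain and Chang also obtained $\gamma=1/10$ for $(t,1/t)$, and asked about general polynomial and rational pairs. For polynomials, Peluse [Pe] obtained the exponent $1/16$ and [DLS] obtained $1/8$. The latter gives progressions $x,x+P(t),x+Q(t)$ in sets of density $\gg p^{-1/12}$. Hong and Lim [HL] obtained a power saving for rational pairs. To my knowledge, no exponent above $1/8$ was known for a curve other than a parabola.

**Corners.** Han, Lacey and Yang [HLY] proved the $L^4\times L^4\to L^2$ analogue of (1) for $\mathcal C$ with exponent $1/8$, for polynomials that have distinct degrees or are both quadratic. They found corners at density $\gg p^{-1/16}$. Li, Shen, Truong and Wu [LSTW] treated all admissible polynomial pairs, again with exponent $1/8$, and reached density $\gg p^{-1/14}$. For rational pairs, Lim [Li] reached density $\gg p^{-1/122880}$.

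### New results

Define the mixed norms

$$
\|f\|_{\rm row}=\big(\mathbb E_y(\mathbb E_x|f|^2)^2\big)^{1/4},\qquad
\|g\|_{\rm col}=\big(\mathbb E_x(\mathbb E_y|g|^2)^2\big)^{1/4}.
$$

Each lies between the $L^2$ and $L^4$ norms. Write $f_0(y)=\mathbb E_xf(x,y)$ and $g_0(x)=\mathbb E_yg(x,y)$.

**Theorem 1.** *For every $d$ there is $p_0(d)$ such that, if $p>p_0(d)$ and $P,Q$ is $d$-admissible, then*

$$
\|\mathcal C(f,g)-f_0g_0\|_2\ll_d q^{-1/4}\,\|f\|_{\rm row}\|g\|_{\rm col} \tag{2}
$$

*for all $f,g:k^2\to\mathbb C$. In particular, for all $f_1,f_2:k\to\mathbb C$,*

$$
\|\mathcal A(f_1,f_2)-\mathbb Ef_1\,\mathbb Ef_2\|_2\ll_d q^{-1/4}\,\|f_1\|_2\|f_2\|_2. \tag{3}
$$

*For $(P,Q)=(t,t^2)$, both estimates hold for all odd $q$.*

Inequality (3) is the case $f(x,y)=f_1(x+y)$, $g(x,y)=f_2(x+y)$ of (2). Thus (2) contains Lewko's estimate as a special case, and it is new even for the parabola.

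**Corollary 2.** *Under the same hypotheses there is $C_d$ such that the following hold whenever $\delta\ge C_dq^{-1/6}$.*

1. *Every $A\subset k^2$ of density $\delta$ contains $(x,y),(x+P(t),y),(x,y+Q(t))$ for at least $\delta^3q^3/128$ triples $(x,y,t)$.*
2. *Every $A\subset k$ of density $\delta$ contains $x,x+P(t),x+Q(t)$ for at least $\delta^3q^2/128$ pairs $(x,t)$.*

*Only configurations of three distinct points are counted.*

The density exponents $1/12$ for polynomial progressions, $1/14$ for polynomial corners and $1/122880$ for rational corners therefore all become $1/6$.

**Theorem 3.**

*(a) For every $d$-admissible pair over every field with $q$ large in terms of $d$, the bound (2) is attained up to a factor depending only on $d$. This remains true with $L^4$ norms on the right.*

*(b) The bound (3) is attained in the same sense if $q$ is a large square and $P,Q$ are defined over $\mathbb F_{\sqrt q}$.*

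*(c) Let $(P,Q)=(t,t^2)$. There is an absolute constant $c>0$ such that, for every sufficiently large prime $p$, some nonzero indicator functions $f_1,f_2$ on $\mathbb F_p$ satisfy*

$$
\|\mathcal A(f_1,f_2)-\mathbb Ef_1\,\mathbb Ef_2\|_2\ge \tfrac12\,p^{-1/2+c}\,\|f_1\|_2\|f_2\|_2.
$$

*Hence the Bourgain–Chang conjecture is false.*

For the one-dimensional parabola operator itself, the exponent in (3) equals Lewko's, and I do not improve it. By (b), it cannot be improved uniformly over finite fields. Over prime fields the best exponent lies in $[1/4,\,1/2-c]$, and its value remains open.

### Method

The reduction of [DLS, HLY] leads to $q\times q$ matrices for which one application of $TT^*$ gives norm $O(q^{3/4})$. Theorem 1 needs $O(q^{1/2})$. Both [KW] and [Le] remark that one could approach the exponent $1/4$ by iterating Cauchy–Schwarz, given square-root cancellation for a sequence of sums in more and more variables. We avoid estimating those sums. Section 2 shows that no growth rate strictly between $q^{1/2}$ and $q$ can occur.

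## 2. A gap principle for operator norms

Let $k_n=\mathbb F_{q^n}$. Fix a nontrivial additive character $\psi$ of $k$ and put $\psi_n=\psi\circ\mathrm{Tr}_{k_n/k}$.

**Theorem 4.** *Let $F(x,y,z)$ be a polynomial over $k$ of degree at most $D$, where $D\ge1$ and $x,y,z$ are blocks of $a,b,c$ variables. Define*

$$
M_n(x,y)=\sum_{z\in k_n^c}\psi_n(F(x,y,z))\qquad(x\in k_n^a,\ y\in k_n^b),
$$

*and let $\rho=\limsup_n\|M_n\|^{1/n}$. Then $\rho$ is zero or an integer power of $\sqrt q$, and*

$$
\|M_n\|\le(4D+5)^{c+(a+b)/2}\rho^n\qquad\text{for every }n\ge1.
$$

The use of high moments below is in the spirit of the Rankin–Deligne tensor power trick. We need the following theorem of Bombieri [Bo2]; see also [Ka, Theorem 12].

**Fact A.** If $G\in k[z_1,\dots,z_N]$ has degree at most $D$, then

$$
\sum_{z\in k_n^N}\psi_n(G(z))=\sum_i m_i\alpha_i^n\qquad(n\ge1).
$$

Here the $\alpha_i$ are distinct nonzero complex numbers, the $m_i$ are nonzero integers, and $\sum_i|m_i|\le(4D+5)^N$.

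Denote this sum by $S(n)$. The radius of convergence of $\sum_n S(n)T^n$ shows that $\limsup_n|S(n)|^{1/n}=\max_i|\alpha_i|$. Consequently

$$
|S(n)|\le(4D+5)^N\Big(\limsup_{m}|S(m)|^{1/m}\Big)^n\qquad(n\ge1). \tag{4}
$$

The second ingredient is a form of the standard orthogonality relations for trace functions.

**Lemma 5.** *Let $G(x,z)$ be a polynomial over $k$ in two blocks of variables, and put $\tau_n(x)=\sum_z\psi_n(G(x,z))$, with all variables in $k_n$. Then*

$$
\limsup_n\Big(\sum_x|\tau_n(x)|^2\Big)^{1/n}
$$

*is zero or an integer power of $q$.*

*Proof.* Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. By the Grothendieck trace formula, $\tau_n$ is the alternating sum of the trace functions of the constructible sheaves $R^i\mathrm{pr}_!\mathcal L_{\psi(G)}$, where $\mathrm{pr}(x,z)=x$. By Deligne [De, Théorème 3.3.1], these sheaves are mixed, with integer weights.

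We may therefore partition $x$-space into finitely many smooth connected locally closed $k$-subschemes $X$, on each of which

$$
\tau_n=\sum_jm_j\,t_{\mathcal F_j,n}\qquad\text{for all }n.
$$

Here $t_{\mathcal F,n}$ is the trace function on $X(k_n)$, and the $m_j$ are nonzero integers. The $\mathcal F_j$ are pairwise non-isomorphic irreducible lisse sheaves on $X$, pure of integer weights $w_j$.

The limit superior in the lemma is the maximum of those for the strata. So it suffices to treat one $X$ for which the sum over $j$ is nonempty. Put $e=\dim X$, $w=\max_j w_j$ and $J=\{j:w_j=w\}$. Purity gives

$$
q^{-n(e+w)}\sum_{x\in X(k_n)}|\tau_n(x)|^2
=\sum_{i,j\in J}m_im_j\,q^{-ne}\sum_{x\in X(k_n)}t_{\mathcal F_i\otimes\mathcal F_j^\vee,n}(x)+O(q^{-n/2}), \tag{5}
$$

with an implied constant independent of $n$.

Let $\mathcal G$ be an irreducible lisse sheaf on $X$, pure of weight $0$. The trace formula and Deligne's theorem give

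$$
q^{-ne}\sum_{x\in X(k_n)}t_{\mathcal G,n}(x)=\sum_\beta\beta^n+O(q^{-n/2}), \tag{6}
$$

where $q^e\beta$ runs over the Frobenius eigenvalues on $H_c^{2e}(X_{\bar k},\mathcal G)$. By Poincaré duality, the numbers $\beta^{-1}$ are the eigenvalues on $H^0(X_{\bar k},\mathcal G^\vee)$. They have modulus $1$.

If some $\beta$ equals $1$, then $\mathcal G^\vee$ has a nonzero section over $X$, so $\mathcal G$ is trivial. If $\mathcal G$ is trivial, then $\beta=1$ occurs exactly once, because Frobenius permutes the geometric components of $X$ cyclically. Thus the Cesàro limit of (6) is $1$ for trivial $\mathcal G$, and $0$ otherwise.

By Chevalley's theorem, $\mathcal F_i\otimes\mathcal F_j^\vee$ is semisimple. By Schur's lemma, it contains the trivial sheaf once if $i=j$, and not at all otherwise. So (5) is a bounded nonnegative sequence with Cesàro limit $\sum_{j\in J}m_j^2>0$. The limit superior for $X$ is therefore $q^{e+w}$. ∎

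*Proof of Theorem 4.* For $j\ge1$, let

$$
S_j(n)=\operatorname{tr}\big((M_nM_n^*)^j\big),\qquad \rho_j=\limsup_nS_j(n)^{1/n}.
$$

Since $\|M_n\|^{2j}\le S_j(n)\le q^{an}\|M_n\|^{2j}$, we have

$$
\rho^{2j}\le\rho_j\le q^a\rho^{2j}. \tag{7}
$$

Expanding the trace writes $S_j(n)$ as an exponential sum in $j(a+b+2c)$ variables, with a phase of degree at most $D$. Put $C=(4D+5)^{c+(a+b)/2}$. By (4) and (7),

$$
\|M_n\|^{2j}\le S_j(n)\le C^{2j}\rho_j^n\le C^{2j}q^{an}\rho^{2jn}.
$$

Taking $2j$-th roots and letting $j\to\infty$ gives $\|M_n\|\le C\rho^n$.

Now suppose $\rho>0$. The number $S_j(n)$ is the sum of the squared moduli of the entries of the alternating product $M_nM_n^*M_n\cdots$ with $j$ factors. Those entries have the form in Lemma 5. Hence $\rho_j=q^{e_j}$ with $e_j\in\mathbb Z$.

Cauchy–Schwarz applied to the singular values gives $S_j(n)^2\le S_{j-1}(n)S_{j+1}(n)$ for $j\ge2$. So the integers $e_{j+1}-e_j$ are nondecreasing. By (7), $e_j/j$ tends to the finite limit $2\log_q\rho$. The differences are therefore eventually constant and equal to this limit, which must be an integer. ∎

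## 3. The matrix estimate

Let $P,Q$ be $d$-admissible. Fix $(u,v)\in k^2\setminus\{0\}$ and put $\lambda=uP+vQ$. This is a nonconstant function of degree at most $2d$.

Define $\pi=(r,s):U^2\to\mathbb A^2$ by

$$
r=P(t_1)-P(t_2),\qquad s=Q(t_1)-Q(t_2).
$$

For $a,b\in k_n$, put

$$
B_n(a,b)=\sum_{\substack{t_1,t_2\in U(k_n)\\ \pi(t_1,t_2)=(a,b)}}\psi_n(\lambda(t_2)).
$$

**Proposition 6.** *If $p>p_0(d)$, or if $(P,Q)=(t,t^2)$ and $p$ is odd, then $\|B_1\|\le(8d+13)^9\sqrt q$.*

We use the Weil–Bombieri bound [Bo1, Theorem 6] in the following form.

**Fact B.** Let $k'$ be a finite field whose characteristic is large in terms of $N$ and $D$. Let $Z\subset\mathbb A^N$ have dimension at most $1$, and be defined over $k'$ by at most $D$ equations and inequations of degree at most $D$. Let $\Phi$ be a quotient of polynomials over $k'$ of degree at most $D$, whose denominator has no zero on $Z$. If $\Phi$ is nonconstant on every one-dimensional geometric component of $Z$, then

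$$
\sum_{z\in Z(k')}\psi'(\Phi(z))\ll_{N,D}|k'|^{1/2}
$$

for every nontrivial additive character $\psi'$ of $k'$.

The assumption on the characteristic excludes nonconstant phases of the form $h^p-h$, since these have degree at least $p$.

*Proof of Proposition 6.* Steps 1–3 show that

$$
\|B_n\|=O(q^{3n/4}). \tag{8}
$$

In these steps, implied constants may depend on everything except $n$ and the matrix indices. The lower bound required on $p$ depends only on $d$. Geometric statements are over $\bar k$.

**Step 1: the entries.** We claim that $\pi^{-1}(a,b)$ is finite when $(a,b)\ne0$.

Let $\Gamma$ be the closure of $(P,Q)(U)$, an irreducible plane curve. If the fibre were infinite, then $\Gamma\cap(\Gamma+(a,b))$ would be infinite, so $\Gamma=\Gamma+(a,b)$. The image of $U$ is cofinite in $\Gamma$, so it would contain $p$ points $z+j(a,b)$, $j\in\mathbb F_p$. The nonconstant function $bP-aQ$ would then take one value at least $p$ times. This is impossible for $p>2d$.

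By Bézout's theorem, $B_n(a,b)=O(1)$ for $(a,b)\ne0$.

On $\pi^{-1}(0,0)$, the function $\lambda(t_2)$ has finite fibres. So Fact B gives $B_n(0,0)=O(q^{n/2})$. It follows that every row of $B_n$ has $\ell^2$ norm $O(q^{n/2})$.

**Step 2: a nonzero mixed derivative.** Define

$$
\sigma=Q'/P',\qquad \kappa=\sigma'/P',\qquad \nu=\lambda'/P'=u+v\sigma.
$$

A nonconstant rational function of degree less than $p$ has nonzero derivative. Thus for $p>4d$, admissibility shows that $P'\ne0$, that $\sigma$ is nonconstant, and that $\kappa,\nu\ne0$. A subscript $i$ on these functions, or on $\lambda$, denotes evaluation at $t_i$.

Let $\Omega\subset U^2$ be the nonempty open set where $P'(t_1)P'(t_2)\ne0$ and $\sigma_1\ne\sigma_2$. On $\Omega$, the differentials $dr,ds$ form a basis. Writing $V_i=P'(t_i)^{-1}\partial/\partial t_i$, the dual basis is

$$
\partial_r=-\frac{\sigma_2V_1+\sigma_1V_2}{\sigma_1-\sigma_2},\qquad
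\partial_s=\frac{V_1+V_2}{\sigma_1-\sigma_2}.
$$

Set $\mu=\partial_s\lambda_2=\nu_2/(\sigma_1-\sigma_2)$. Direct differentiation gives

$$
V_1\mu=-\frac{\kappa_1\nu_2}{(\sigma_1-\sigma_2)^2},\qquad
V_2\mu=\frac{\kappa_2\nu_1}{(\sigma_1-\sigma_2)^2},\qquad
\partial_r\mu=\frac{\kappa_1\sigma_2\nu_2-\kappa_2\sigma_1\nu_1}{(\sigma_1-\sigma_2)^3}.
$$

Suppose $\partial_r\mu=0$. Separating variables shows that $\kappa/(\sigma\nu)$ is a nonzero constant $c_0$. Equivalently,

$$
d\sigma/\sigma=c_0\,d\lambda
$$

as differentials on $\mathbb P^1$. The left side has only simple poles. But $\lambda$ has a pole of some order $e$ with $1\le e\le2d<p$, and there $d\lambda$ has a pole of order $e+1\ge2$. This contradiction shows that $\partial_r\mu\ne0$.

The closure of the image of $(r,s,\mu):\Omega\to\mathbb A^3$ is an irreducible surface. Let $H(R,S,M)$ be an irreducible polynomial defining it.

We claim that $H$ involves $R$. Otherwise $H(s,\mu)=0$. Applying $\partial_r$ gives $H_M(s,\mu)=0$, and then applying $\partial_s$ gives $H_S(s,\mu)=0$. So $H$ divides both of its partial derivatives, and they vanish identically. Then $H$ is a $p$-th power, which contradicts irreducibility.

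For $a\in\bar k$, write $H_a=H(a,S,M)$. This polynomial is nonzero, because $H$ is irreducible and $r$ is nonconstant. Call $a,a'$ *related* if $H_a$ and $H_{a'}$ have a common irreducible factor.

Each $a$ is related to at most $(\deg H)^2$ elements. Indeed, $H_a$ has at most $\deg H$ irreducible factors $G(S,M)$. None of them divides $H$, since $H$ is irreducible and involves $R$. So $H$ is a nonzero polynomial in $R$ over the domain $\bar k[S,M]/(G)$, and it has at most $\deg H$ roots $a'$.

**Step 3: correlations of rows.** Let $X_a=\{r=a\}\subset U^2$. Call $a$ *good* if $a\ne0$ and $X_a\setminus\Omega$ is finite. The set $U^2\setminus\Omega$ has finitely many components, each of dimension at most $1$ and contained in at most one $X_a$. So all but finitely many $a\in\bar k$ are good.

Let $a,a'\in k_n$ be good and unrelated. Then

$$
(B_nB_n^*)(a,a')=\sum_{(z,z')\in Z(k_n)}\psi_n(\Phi(z,z')),
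$$

where

$$
Z=\{(z,z')\in X_a\times X_{a'}:s(z)=s(z')\},\qquad
\Phi=\lambda_2(z)-\lambda_2(z').
$$

By Step 1, $s$ has finite fibres on $Z$, so $\dim Z\le1$.

Let $Y$ be a one-dimensional component of $Z$. The function $s$ is nonconstant on $Y$, hence so are $z$ and $z'$. Since $a,a'$ are good, both $z$ and $z'$ lie in $\Omega$ on a dense open part of $Y$.

The functions $r(z)$ and $r(z')$ are constant on $Y$. So the differentials of all four coordinates on $Y$ are multiples of $ds$. In particular $ds\ne0$ on $Y$, and

$$
d\Phi=(\mu(z)-\mu(z'))\,ds.
$$

If $\Phi$ were constant on $Y$, then $\mu(z)=\mu(z')$ there. The points $(s(z),\mu(z))$ would give infinitely many common zeros of $H_a$ and $H_{a'}$, making $a,a'$ related. Hence $\Phi$ is nonconstant on $Y$.

The equations of $Z$ and the function $\Phi$ have degrees bounded in terms of $d$. Fact B therefore gives

$$
(B_nB_n^*)(a,a')=O(q^{n/2}).
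$$

For related $a,a'$, the entry is $O(q^n)$ by Step 1.

Let $B_n'$ consist of the good rows. Each row of the Hermitian matrix $B_n'B_n'^*$ has absolute sum $O(q^{3n/2})$, so $\|B_n'\|=O(q^{3n/4})$. The $O(1)$ remaining rows contribute $O(q^{n/2})$. This proves (8).

For the parabola, (8) can be checked directly for every odd $p$. If $a\ne0$, then

$$
B_n(a,b)=\psi_n\big(\lambda((b/a-a)/2)\big).
$$

For nonzero $a'\ne\pm a$, the correlation of rows $a,a'$ has a nonconstant phase of degree at most $2$ in $b$. Its modulus is therefore at most $q^{n/2}$. Row $0$ has at most one nonzero entry, of modulus at most $q^{n/2}$. The same row-sum argument gives (8).

**Step 4: applying the gap principle.** Write $P=P_*/T$ and $Q=Q_*/T$, where $T$ is the product of the two denominators. The polynomials $P_*,Q_*,T$ have degree at most $2d$. Then $B_n(a,b)$ is the sum of $\psi_n\big(w_2(uP_*(t_2)+vQ_*(t_2))\big)$ over the solutions $(t_1,t_2,w_1,w_2)\in k_n^4$ of

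$$
w_1T(t_1)=1,\qquad w_2T(t_2)=1,
$$

$$
w_1P_*(t_1)-w_2P_*(t_2)=a,\qquad w_1Q_*(t_1)-w_2Q_*(t_2)=b.
$$

Detect each equation using $1_{E=0}=q^{-n}\sum_{z\in k_n}\psi_n(zE)$. This puts $M_n=q^{4n}B_n$ in the form of Theorem 4, with blocks of $1,1,8$ variables and $D=2d+2$.

By (8), $\rho\le q^{4+3/4}$. Since $\rho$ is zero or an integer power of $\sqrt q$, it follows that $\rho\le q^{4+1/2}$. Theorem 4 with $n=1$ now gives $\|B_1\|\le(8d+13)^9q^{1/2}$. ∎

## 4. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The reduction follows [DLS, HLY], keeping the mixed norms as in [LSTW]. Put

$$
K(\xi,\eta)=\frac1q\sum_{t\in U(k)}\psi(\xi P(t)+\eta Q(t)),\qquad K_0=K-1_{\{(0,0)\}}.
$$

We have $K(0,0)=1+O_d(1/q)$. Fact B, or the Gauss sum bound for the parabola, then shows that $|K_0|\ll_dq^{-1/2}$ everywhere.

For $(u,v)\in k^2$, define the matrix

$$
N_{u,v}(\xi,\eta)=K_0(\xi,\eta)\overline{K_0(\xi-u,\eta-v)}.
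$$

Suppose $(u,v)\ne0$. Replacing $K_0$ by $K$ changes at most two entries, each by $O_d(q^{-1/2})$. With $B_1$ as in Section 3,

$$
K(\xi,\eta)\overline{K(\xi-u,\eta-v)}=q^{-2}\sum_{a,b\in k}\psi(\xi a)B_1(a,b)\psi(b\eta).
$$

The matrix $(\psi(\xi a))_{\xi,a}$ has norm $\sqrt q$. So Proposition 6 gives

$$
\|N_{u,v}\|\ll_dq^{-1/2}\qquad((u,v)\ne0). \tag{9}
$$

Expand $f(x,y)=\sum_\xi f_\xi(y)\psi(\xi x)$ and $g(x,y)=\sum_\eta g_\eta(x)\psi(\eta y)$. Then

$$
\mathcal C(f,g)(x,y)-f_0(y)g_0(x)=\sum_{\xi,\eta}K_0(\xi,\eta)f_\xi(y)g_\eta(x)\psi(\xi x+\eta y).
$$

Squaring and averaging gives

$$
\|\mathcal C(f,g)-f_0g_0\|_2^2=\sum_{u,v}\sum_{\xi,\eta}N_{u,v}(\xi,\eta)F_{u,v}(\xi)G_{u,v}(\eta), \tag{10}
$$

where

$$
F_{u,v}(\xi)=\mathbb E_y\,f_\xi(y)\overline{f_{\xi-u}(y)}\psi(vy),\qquad
G_{u,v}(\eta)=\mathbb E_x\,g_\eta(x)\overline{g_{\eta-v}(x)}\psi(ux).
$$

The functions $F_{0,0}$ and $G_{0,0}$ are nonnegative, with sums $\|f\|_2^2$ and $\|g\|_2^2$. So the term $(u,v)=0$ in (10) is $O_d(q^{-1}\|f\|_2^2\|g\|_2^2)$.

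By Parseval's identity,

$$
\sum_{u,v,\xi}|F_{u,v}(\xi)|^2=\mathbb E_y\sum_{u,\xi}|f_\xi(y)|^2|f_{\xi-u}(y)|^2=\|f\|_{\rm row}^4.
$$

Likewise $\sum_{u,v,\eta}|G_{u,v}(\eta)|^2=\|g\|_{\rm col}^4$. By (9) and Cauchy–Schwarz, the remaining terms of (10) total $O_d(q^{-1/2}\|f\|_{\rm row}^2\|g\|_{\rm col}^2)$. Taking square roots proves (2), and hence (3). ∎

*Proof of Corollary 2.* Let $A\subset k^2$ have density $\delta$. Put $\alpha(y)=\mathbb E_x1_A(x,y)$ and $\beta(x)=\mathbb E_y1_A(x,y)$.

Let $f=1_A/\alpha$ on rows with $\alpha\ge\delta/4$, and $f=0$ elsewhere. Define $g=1_A/\beta$ in the same way on columns. Then

$$
0\le f,g\le(4/\delta)1_A,\qquad \|f\|_{\rm row},\ \|g\|_{\rm col}\le(4/\delta)^{1/2}.
$$

Let $A'$ be the set of $(x,y)\in A$ with $\alpha(y),\beta(x)\ge\delta/4$. Its density $\delta'$ is at least $\delta/2$, and $f_0g_0=1$ on $A'$. By (2),

$$
\mathbb E[1_{A'}\,\mathcal C(f,g)]\ge\delta'-O_d\big(q^{-1/4}\delta^{-1}\sqrt{\delta'}\big)\ge\delta'/2\ge\delta/4,
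$$

provided $C_d$ is large enough. Therefore $\mathbb E[1_A\,\mathcal C(1_A,1_A)]\ge\delta^3/64$, which gives at least $\delta^3q^3/64$ triples.

At most $4d$ values of $t$ are zeros of $P$, $Q$ or $P-Q$. They account for at most $4d\delta q^2\le\delta^3q^3/128$ triples, and we discard these. This proves part 1.

For part 2, apply this argument to $\{(x,y):x+y\in A\}$. Each pair counted in part 2 arises from exactly $q$ triples. ∎

## 5. Proof of Theorem 3

### Parts (a) and (b)

**(a)** For $\eta\in k$, put

$$
h_\eta(x)=\sum_{t\in U(k):\,P(t)=x}\psi(\eta Q(t)).
$$

Then $|h_\eta|\le d$. By orthogonality, $\sum_\eta\|h_\eta\|_2^2\ge|U(k)|\ge q-2d$. So for large $q$, some $\eta\ne0$ has $\|h_\eta\|_2^2\ge1/2$.

Take $f(x,y)=\overline{h_\eta(x)}$ and $g(x,y)=1_{x=0}\,\psi(\eta y)$. Then $g_0=0$ and

$$
\mathcal C(f,g)(x,y)=1_{x=0}\,\psi(\eta y)\|h_\eta\|_2^2.
$$

The left side of (2) is at least $\frac12q^{-1/2}$, while $\|f\|_{\rm row}\|g\|_{\rm col}\le\|f\|_4\|g\|_4\le dq^{-1/4}$.

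**(b)** Let $f_1=f_2$ be the indicator of $\mathbb F_{\sqrt q}$. On this subfield,

$$
\mathcal A(f_1,f_2)-\mathbb Ef_1\,\mathbb Ef_2\ge(\sqrt q-2d-1)/q.
$$

The left side of (3) is therefore $\gg q^{-3/4}$, while $\|f_1\|_2\|f_2\|_2=q^{-1/2}$. ∎

### Part (c)

We use the mechanism of Pohoata's counterexample to the Elekes–Rónyai problem [Po]: squares occupy few residue classes modulo a product of split primes. That work builds on OpenAI's unit distance construction (see [A+]). We pass to $\mathbb F_p$ by making $p$ split as well, as Bloom, Sawin, Schildkraut and Zhelezov do for the sum–product problem [BSSZ]. The fields come from the Frobenius-cutting argument of Hajir, Maire and Ramakrishna [HMR].

**Lemma 7.** *There are an integer $\Delta$ and distinct odd primes $\ell_1,\dots,\ell_J$, with*

$$
\theta:=(2/3)^J\le\frac1{100\,\Delta^{3/2}}, \tag{11}
$$

*such that the following holds. For every prime $p\nmid\Delta$ and every power of two $n$, there is a totally real number field of degree $n$ and discriminant at most $\Delta^n$ in which $\ell_1,\dots,\ell_J,p$ split completely.*

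*Proof.* Let $\Sigma$ consist of the first $m$ primes congruent to $1$ modulo $4$, where $m$ is a large constant. Their product $\Delta$ is $\exp(O(m\log m))$. Put $J=\lfloor m^2/8\rfloor$. For large $m$, (11) holds and

$$
m+J+2<(m-1)^2/4. \tag{12}
$$

Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $\Sigma$. Its Frattini quotient is the Galois group of $E=\mathbb Q(\sqrt\ell:\ell\in\Sigma)$, so its generator rank is $m$. By Shafarevich's bound [Ko, Chapter 11], its relation rank is at most $m+1$.

Choose distinct odd primes $\ell_1,\dots,\ell_J$ that split completely in $E$. Their Frobenius elements lie in the Frattini subgroup of $G$.

Given $p$, let $G'$ be the quotient of $G$ by the closed normal subgroup generated by one Frobenius element at each of $\ell_1,\dots,\ell_J,p$. Then $G'$ has generator rank at least $m-1$ and relation rank at most $m+J+2$.

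The Golod–Shafarevich theorem [Ko, Chapter 7] says that a nontrivial finite $2$-group of generator rank $m'$ has relation rank greater than $m'^2/4$. By (12), $G'$ is infinite. It therefore has an open normal subgroup of index $n$.

The fixed field of this subgroup is totally real and has the required splitting. It is ramified only at $\Sigma$, and only tamely, so its discriminant is at most $\Delta^n$. ∎

Put $W=\ell_1\cdots\ell_J$, an absolute constant. Let $p>\max(\Delta,W^3)$ be prime, and let $n$ be the largest power of two with $W^{3n}<p$. Then $W^{6n}\ge p$, so

$$
2^n\ge p^c,\qquad\text{where } c=\frac{\log2}{6\log W}. \tag{13}
$$

Let $\mathcal O$ be the ring of integers of the field from Lemma 7. The real embeddings make $\mathcal O$ a lattice in $\mathbb R^n$ of covolume at most $\Delta^{n/2}$. Write $\mathcal B(X)=\mathcal O\cap[-X,X]^n$. We need two counts.

- We have $|\mathcal B(X)|\ge(X/\sqrt\Delta)^n$. Indeed, by averaging, some translate of $[0,X]^n$ contains at least this many lattice points. Subtract one of them from all of them.
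- For an integer $h\ge1$, each residue class modulo $h\mathcal O$ contains at most $(2X/h+1)^n$ points of $\mathcal B(X)$. Indeed, a nonzero algebraic integer has a conjugate of modulus at least $1$, so these points are $h$-separated in the supremum norm.

Define

$$
A_0=\mathcal B(W),\qquad A_1=A_0+A_0,\qquad A_2=\{Wa+b^2:a,b\in A_0\}.
$$

Then $N:=|A_0|\ge(W/\sqrt\Delta)^n$ and $|A_1|\le(5W)^n$.

The set $A_2$ lies in $\mathcal B(2W^2)$, and its elements are squares modulo $W\mathcal O$. Since $\mathcal O/W\mathcal O\cong\prod_i\mathbb F_{\ell_i}^{\,n}$, the number of square residues is

$$
\prod_i\Big(\frac{\ell_i+1}{2}\Big)^n\le(\theta W)^n.
$$

Hence $|A_2|\le(\theta W)^n(5W)^n$. By (11),

$$
|A_1||A_2|\le(25\theta W^3)^n\le\Big(\frac{W^3}{4\Delta^{3/2}}\Big)^n\le\min\big(4^{-n}N^3,\ p/4\big). \tag{14}
$$

Since $p$ splits, there is a ring homomorphism $\phi:\mathcal O\to\mathbb F_p$. It is injective on $A_0$, because a nonzero difference of two elements of $A_0$ has norm of absolute value at most $(2W)^n<p$. Set

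$$
X_0=W^{-1}\phi(A_0),\qquad X_1=W^{-1}\phi(A_1),\qquad X_2=W^{-2}\phi(A_2).
$$

Then $|X_0|=N$. For all $x,t\in X_0$ we have $x+t\in X_1$ and $x+t^2\in X_2$.

Take $f_i=1_{X_i}$ for $i=1,2$. On $X_0$ we have $\mathcal A(f_1,f_2)\ge N/p$, whereas (14) gives $\mathbb Ef_1\,\mathbb Ef_2\le1/(4p)$. Therefore

$$
\|\mathcal A(f_1,f_2)-\mathbb Ef_1\,\mathbb Ef_2\|_2\ge\tfrac12(N/p)^{3/2}.
$$

On the other hand, (14) gives

$$
\|f_1\|_2\|f_2\|_2\le2^{-n}N^{3/2}/p.
$$

By (13), the ratio is at least $\frac12\,2^np^{-1/2}\ge\frac12\,p^{-1/2+c}$. ∎
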